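\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\lv}{\mathfrak l}
\newcommand{\m}{\mathfrak m}
\newcommand{\tor}{\mathfrak t}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Reg}{Reg}

\begin{document}

\title[Torons and the weak coupling limit]{Torons and the weak coupling limit of\\ lattice gauge theory on the torus}
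\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the weak coupling asymptotics of the partition function, and the limit of the Gibbs measure, for lattice gauge theory on a finite periodic lattice of any dimension $d\geq2$ with any compact, connected structure group. For a simple group with Coxeter number $h$, the regular flat connections dominate if $2/d+1/h>1$, the central ones dominate if $2/d+1/h<1$, and a logarithm appears in the case of equality. This also gives the asymptotic Haar measure of the set of almost commuting $d$-tuples. As an application, we prove the power law predicted by Krauth and Staudacher for the eigenvalue density of bosonic Yang--Mills integrals, and show that it needs a logarithmic correction in exactly two cases.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ever since the work of Wilson \cite{wilson}, gauge theories have been studied on finite lattices with periodic boundary conditions. Gonz\'alez-Arroyo, Jurkiewicz and Korthals Altes \cite{gjk} observed that the Gaussian approximation at weak coupling can break down on such a lattice. The minima of the action, which they called torons, form a singular variety, and at its singular points some fluctuations are quartic. This zero-momentum problem was taken up for $\SU(N)$ in \cite{cgjk}, and in the Hamiltonian setting by L\"uscher \cite{luescher}. In this paper we give a rigorous solution at leading order, for all compact, connected groups and all dimensions.

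Let $G$ be a compact, connected Lie group of dimension $m$ and rank $r$. Let $V=\prod_{i=1}^d\Z/L_i\Z$ be a periodic lattice with $n$ sites, where $d\geq 2$. A gauge field $U$ assigns an element of $G$ to each of the $dn$ links, and its Wilson action $S(U)\geq 0$ measures how far the holonomies around the plaquettes are from the identity. The problem is to describe
\[
Z(\beta)=\int_{G^{dn}}e^{-\beta S(U)}\,dU,\qquad \PP_\beta=Z(\beta)^{-1}e^{-\beta S(U)}\,dU,\qquad \beta\to+\infty .
\]
When $n=1$, the zeros of $S$ are the commuting $d$-tuples in $G$. One is then asking how likely it is that $d$ random elements almost commute, and what they look like when they do.

For analytic $S$, resolution of singularities shows that $Z(\beta)\sim C\beta^{-\lambda}(\log\beta)^b$ for some $\lambda$ and $b$, see \cite{agv}, but it does not tell us their values. To see where the difficulty lies, apply Laplace's method along the smooth set of flat connections whose holonomies are generic elements of a maximal torus $T$. This produces the exponent $(d-1)(nm-r)/2$, together with a density on $T^d$ that behaves near the identity like
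\[
\prod_{\alpha}\big(\alpha(\theta_1)^2+\dots+\alpha(\theta_d)^2\big)^{1-d/2},
\]
the product being over the roots. For most $G$ and $d$ this is not integrable, and the exponent is wrong. One has to compare all strata of the variety of flat connections, including those on components that do not come from a maximal torus \cite{bfm}, and to control the regions where the strata meet.

We shall show that near any flat connection the action is, up to a factor tending to one, the sum of a non-degenerate quadratic form and of the Yang--Mills potential
\begin{equation}\label{eq:Y}
Y(X)=\frac12\sum_{i<j}\big|[X_i,X_j]\big|^2
\end{equation}
of the isotropy algebra. After blowing up the origin, $Y$ has the same structure, with smaller algebras. The contributions that arise in this iteration are ordered by a single number, the Coxeter number $h=m/r-1$.

The main results are Theorems \ref{thm:general} and \ref{thm:main}. For simple $G$ they state that
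\[
Z(\beta)\sim C\,\beta^{-(d-1)(n-1)m/2}\cdot
\begin{cases}
\beta^{-(d-1)(m-r)/2}, & 2/d+1/h>1,\\
\beta^{-dm/4}\log\beta, & 2/d+1/h=1,\\
\beta^{-dm/4}, & 2/d+1/h<1,
\end{cases}
\]
with a formula for $C$ in each case. In the first case, the holonomies around the torus have an explicit limiting density on $T^d$. In the other two they converge to the centre of $G$. Their distance from it is $\beta^{-u}$ in the second case, with $u$ asymptotically uniform on $[0,1/4]$. In the third case the distance is of order $\beta^{-1/4}$, and the rescaled fluctuations follow the non-Gaussian law with density proportional to $e^{-Y}$. The second case consists of $\su(2)$ in dimension four and $\su(3)$ in dimension three. Twisted boundary conditions are covered as well. The lattice is fixed throughout, and we claim no uniformity in its size.

Section \ref{sec:flat} introduces the setting, and Section \ref{sec:laplace} contains two general lemmas on Laplace integrals. The normal form of the action is derived in Section \ref{sec:orbit}, and the iteration is carried out in Section \ref{sec:matrix}. The main results are stated and proved in Section \ref{sec:main}. In Section \ref{sec:eigen} we determine the decay of the eigenvalue density of the limiting matrix model, for which Krauth and Staudacher \cite{ks2} had predicted a power law.

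For $\SU(N)$, the competition between regular and singular torons was analyzed by power counting in \cite{gjk,cgjk}, and the picture that we establish goes back to these papers. Krauth and Staudacher \cite{ks1} proposed conditions for the convergence of $\int e^{-Y}$. Austing and Wheater \cite{aw1,aw2} settled that question for all simple groups and proved the finiteness of moments below a critical degree, using radial scaling and an induction over subalgebras. Our iteration follows the same pattern and contains their convergence criterion. What it adds at the level of matrix integrals is limit theorems in place of bounds, also in the divergent cases. Rigorous results on the weak coupling limit of the gauge field itself are known on surfaces, see Forman \cite{forman}, Sengupta \cite{sengupta} for $\SU(2)$ and $\mathrm{SO}(3)$ on the torus, and Dang--Nohra \cite{dn}. In higher dimensions, Chatterjee \cite{chatterjee} found the leading term of the free energy with free boundary conditions, where there are no torons. Bonzom and Smerlak \cite{bs} computed the contribution of the smooth flat connections on a general $2$-complex, and identified the singular ones as the main limitation of that approach. Iterating along isotropy types is also the technique of Br\"uning--Heintze \cite{bh} and Ramacher \cite{ramacher} in equivariant spectral asymptotics, where, in contrast to our situation, the principal stratum always gives the leading term.

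\section{Gauge fields and flat connections}\label{sec:flat}

\subsection*{Generalities}
Let $G$, $m$, $r$, $V$, $n$ and $d$ be as above, with arbitrary $L_i\geq1$, and let $Z_G$ be the centre of $G$. We fix an invariant inner product on the Lie algebra $\g$, and a smooth class function $s:G\to[0,\infty)$ which vanishes only at $1$ and satisfies
\[
s(e^X)=\tfrac12|X|^2+O(|X|^3).
\]
Wilson's choice is $s(g)=\operatorname{Re}\operatorname{tr}(1-\pi(g))$ for a faithful unitary representation $\pi$. All volumes are Riemannian volumes, and $\vol(K/H)=\vol K/\vol H$ for compact groups $H\subset K$.

The gauge group is $\G=G^V$ with the product metric. For $g\in\G$, put $\mathbf s(g)=\sum_{x\in V}s(g(x))$, and let $(\sigma_ig)(x)=g(x+e_i)$ be the shift in the $i$-th direction. The space of gauge fields is $\A=\G^d$, and $\G$ acts isometrically on it by
\[
(g\cdot U)_i=g\,U_i\,\sigma_i(g)^{-1}.
\]
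We represent sites by coordinates $0\leq x_i<L_i$. A \emph{twist} \cite{thooft} is a family $\zeta=(\zeta_{ij})_{i<j}$ of elements of $Z_G$. Define $z_{ij}\in\G$ by $z_{ij}(x)=\zeta_{ij}^{-1}$ if $x_i=L_i-1$ and $x_j=L_j-1$, and by $z_{ij}(x)=1$ otherwise. The action is the $\G$-invariant function
\[
S(U)=\sum_{i<j}\mathbf s(z_{ij}U_{ij}),\qquad U_{ij}=U_i\,\sigma_i(U_j)\,\sigma_j(U_i)^{-1}U_j^{-1}.
\]
Periodic boundary conditions correspond to $\zeta=1$. The holonomies around the torus, or Polyakov loops, are
\[
P_i(U)=U_i(0)U_i(e_i)\cdots U_i((L_i-1)e_i),\qquad P=(P_1,\dots,P_d):\A\to G^d .
\]

\subsection*{Flat connections}
The zeros of $S$ are called flat connections. For $g\in G^d$, define $A^g\in\A$ by $A^g_i(x)=g_i$ if $x_i=L_i-1$, and $A^g_i(x)=1$ otherwise. It is flat if and only if
\begin{equation}\label{eq:comm}
g_ig_jg_i^{-1}g_j^{-1}=\zeta_{ij},\qquad i<j.
\end{equation}
We consider only twists for which \eqref{eq:comm} has a solution.

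\begin{lemma}\label{lem:flat}
A flat connection $A$ is gauge equivalent to $A^{P(A)}$, and a gauge transformation taking $A^g$ to $A^{g'}$ is constant. The map $y\mapsto y(0)$ is an isomorphism from the isotropy algebra of $A$ onto the centralizer of $P(A)$ in $\g$, and $|y|^2=n|y(0)|^2$ on this algebra.
\end{lemma}

\begin{proof}
The links $(x,i)$ with $x_i\neq L_i-1$ form a box, which becomes simply connected when its plaquettes are filled in. These plaquettes are untwisted, so a gauge transformation equal to $1$ at $0$ makes $A$ trivial on the box. Flatness at the plaquettes with $x_i=L_i-1$ and $x_j\neq L_j-1$ then shows that all remaining links in direction $i$ carry the same element, namely $P_i(A)$. A gauge transformation preserving triviality on the box is constant. The last assertion is now clear for $A^g$, and follows in general by conjugation.
\end{proof}

\section{Laplace integrals with singular zero sets}\label{sec:laplace}

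\subsection*{Local orders}
Write $\omega_{\lambda,b}(\beta)=\beta^{-\lambda}(\log\beta)^b$. Convergence of measures always means convergence against continuous, compactly supported functions as $\beta\to+\infty$.

Let $F\geq0$ be a continuous function on a Riemannian manifold $M$. We say that $F$ has \emph{order} $(\lambda,b)$ at a zero $A$ if there is a Radon measure $\nu_A$ near $A$, with $A\in\supp\nu_A$, which has the following property. For each $\eta>0$ there is a neighbourhood $\mathcal U$ of $A$ such that, for all $0\leq\varphi\in C_c(\mathcal U)$, the upper and lower limits of
\[
\omega_{\lambda,b}(\beta)^{-1}\int_Me^{-\beta F}\varphi\,dM
\]
lie between $(1-\eta)\nu_A(\varphi)$ and $(1+\eta)\nu_A(\varphi)$. Among finitely many orders, the \emph{leading} one is that with the smallest $\lambda$ and, subject to this, the largest $b$.

\begin{lemma}\label{lem:glue}
Suppose that $F$ has zeros, that it has an order at each of them, and that only finitely many orders occur. If $(\lambda,b)$ is the leading one, then $\omega_{\lambda,b}^{-1}e^{-\beta F}dM$ converges to a Radon measure $\nu$. Its support is the set of zeros of order $(\lambda,b)$. For each such zero $A$ and each $\eta>0$, one has $(1-\eta)\nu_A\leq\nu\leq(1+\eta)\nu_A$ near $A$.
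\end{lemma}

\begin{proof}
Let $0\leq\varphi\in C_c(M)$ and $0<\eta<1$. By a partition of unity, $\varphi$ is a finite sum of non-negative functions, each supported either in $\{F>0\}$ or in one of the neighbourhoods $\mathcal U$. After division by $\omega_{\lambda,b}$, only the terms belonging to zeros of leading order survive in the limit. Hence the upper limit for $\varphi$ is finite, and at most $(1+\eta)/(1-\eta)$ times the lower limit. As $\eta$ is arbitrary, the limit exists, and it defines a positive linear functional. The remaining assertions follow from the definition of the order.
\end{proof}

\subsection*{Blowing up the vertex of a cone}
For a homogeneous function, the behaviour at the origin is determined by the behaviour away from it.

\begin{lemma}\label{lem:cone}
Let $F\geq0$ be continuous and homogeneous of degree $4$ on $\R^\ell$. Suppose that $\omega_{\lambda,b}^{-1}e^{-\beta F}dX$ converges on $\R^\ell\setminus\{0\}$ to a Radon measure $\nu'\neq0$, where $\lambda>0$, and put $\gamma=4\lambda-\ell$.
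\begin{enumerate}
\item If $\gamma<0$ and $b=0$, then $\beta^\lambda e^{-\beta F}dX$ converges on $\R^\ell$ to the extension of $\nu'$ which has no mass at $0$. Its support contains $0$.
\item If $\gamma=0$ and $b=0$, put $J=\nu'\{1\leq|X|\leq2\}/(4\log2)$. Then $J>0$ and $\omega_{\lambda,1}^{-1}e^{-\beta F}dX\to J\delta_0$. Moreover, for $\rho>0$ and $0<u\leq1/4$,
\begin{equation}\label{eq:log}
\int_{\beta^{-u}\leq|X|\leq\rho}e^{-\beta F}dX\sim4uJ\,\omega_{\lambda,1}(\beta).
\end{equation}
\item If $\gamma>0$, then $J=\int e^{-F}dX$ is finite, and $\beta^{\ell/4}e^{-\beta F}dX\to J\delta_0$. Moreover, if $p:\R^\ell\to\R$ is continuous and positively homogeneous of degree $1$, then
\begin{equation}\label{eq:tail}
\omega_{\lambda,b}(\beta)^{-1}\int_{p>1}e^{-\beta F}dX\longrightarrow\nu'\{p>1\}<\infty .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Scaling shows that $\nu'(tB)=t^{-\gamma}\nu'(B)$ for $t>0$. For $p$ as in (3), a compact subset of $\{p=1\}$ has disjoint dilates, and so it is $\nu'$-null by local finiteness. This applies in particular to spheres. Therefore the bounded function
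\[
Q(\beta)=\int_{1\leq|X|\leq2}e^{-\beta F}dX
\]
satisfies $Q\sim q\,\omega_{\lambda,b}$, where $q=\nu'\{1\leq|X|\leq2\}>0$. The integral of $e^{-\beta F}$ over the shell $2^k\leq|X|\leq2^{k+1}$ equals $2^{k\ell}Q(2^{4k}\beta)$.

Suppose that $b=0$. Then $\tilde Q(\beta)=\beta^\lambda Q(\beta)$ is bounded on $(0,\infty)$ and tends to $q$, and the $k$-th shell contributes
\[
\beta^{-\lambda}\,2^{-\gamma k}\,\tilde Q(2^{4k}\beta).
\]
If $\gamma<0$, a ball of radius $\rho$ thus contributes $O(\rho^{-\gamma}\beta^{-\lambda})$ uniformly in $\beta$. Together with the homogeneity of $\nu'$, this proves (1).

If $\gamma=0$, the region in \eqref{eq:log} consists of $u\log\beta/\log2+O(1)$ shells. Given $\eta>0$, all but a bounded number of them satisfy $|\tilde Q(2^{4k}\beta)-q|<\eta$. This gives \eqref{eq:log}. The ball $|X|\leq\beta^{-1/4}$ contributes $O(\beta^{-\lambda})$, as does any compact set not containing $0$, and (2) follows.

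Finally, let $\gamma>0$. For $k\geq0$ and $\beta\geq2$, the $k$-th shell contributes at most $C2^{-\gamma k}(1+k)^b\omega_{\lambda,b}(\beta)$. This is summable in $k$, so $J<\infty$, and the convergence to $J\delta_0$ follows by scaling. The set $\{p>1\}$ stays away from $0$ and has $\nu'$-null boundary, so the same bound gives \eqref{eq:tail}.
\end{proof}

\section{Analysis of the action near an orbit}\label{sec:orbit}

We treat two situations at once. In both, a compact, connected group $K$, whose Lie algebra $\kk$ carries an invariant inner product, acts isometrically on $M$ and preserves $F$. Let $A$ be a zero of $F$.

\smallskip
\noindent\emph{The lattice.} Here $K=\G$, $M=\A$ and $F=S$. The automorphisms $\tau_i(g)=A_i\sigma_i(g)A_i^{-1}$ of $\G$ preserve $\mathbf s$, and they commute because $A_{ij}$ is central. We denote their differentials by the same letters, and put
\[
\nabla_i=\tau_i-1,\qquad c(a)=(e^{a_i}A_i)_i,\qquad a\in\kk^d.
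\]
Since $z_{ij}A_{ij}=1$, we have
\begin{equation}\label{eq:Fl}
F(c(a))=\sum_{i<j}\mathbf s\big(e^{a_i}e^{\tau_ia_j}e^{-\tau_ja_i}e^{-a_j}\big).
\end{equation}

\noindent\emph{The matrix model.} Here $K$ acts on $M=\kk^d$ by the adjoint action, and $F=Y$ is given by \eqref{eq:Y}. We put $\nabla_i=\ad A_i$ and $c(a)=A+a$, so that
\begin{equation}\label{eq:Fm}
F(c(a))=\frac12\sum_{i<j}\big|\nabla_ia_j-\nabla_ja_i+[a_i,a_j]\big|^2 .
\end{equation}

In both situations the differential of $c$ at $0$ is an isometry. The operators $\nabla_i$ commute with each other and with each other's adjoints, and the infinitesimal action of $y\in\kk$ at $A$ is $-\nabla y=-(\nabla_iy)_i$. The isotropy algebra is therefore $\h=\h_A=\bigcap_i\ker\nabla_i$. We set
\[
\m=\h^\perp,\qquad\Delta=\sum_i\nabla_i^*\nabla_i,\qquad\D_A=\det\Delta|_\m>0,\qquad W=\Big\{w\in\m^d:\sum_i\nabla_i^*w_i=0\Big\},
\]
and let $\Delta$ act componentwise on $\kk^d$. Finally, we define
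\[
\Theta:\m\times\h^d\times W\longrightarrow M,\qquad\Theta(y,X,w)=e^y\cdot c(X+w).
\]

\begin{proposition}\label{prop:normal}
\begin{enumerate}
\item The map $\Theta$ is a diffeomorphism near $0$, with Jacobian $\D_A^{1/2}$ at $0$. One has $\dim W=(d-1)\dim\m$ and $\det\Delta|_W=\D_A^{d-1}$.
\item With $Y$ the potential \eqref{eq:Y} of $\h$,
\[
F(\Theta(y,X,w))=\big(1+O(|X|+|w|)\big)\Big(Y(X)+\tfrac12\langle\Delta w,w\rangle\Big).
\]
\item If $X$ is small and $Y(X)=0$, the isotropy algebra of $\Theta(y,X,0)$ is conjugate to the centralizer of $X$ in $\h$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The decomposition $\kk^d=\nabla\m\oplus\h^d\oplus W$ is orthogonal, and $\nabla^*\nabla=\Delta$. This gives the Jacobian and the dimension. Since $\nabla$ intertwines $\Delta|_\m$ with $\Delta|_{\nabla\m}$, and $\m^d=\nabla\m\oplus W$, the formula for the determinant follows.

(2) By invariance we may take $y=0$. Put $f=F\circ c$. By \eqref{eq:Fl} or \eqref{eq:Fm}, $f$ is invariant under the orthogonal maps $\tau_i$, respectively $e^{t\nabla_i}$ with $t\in\R$, acting diagonally on $\kk^d$. Their common fixed space is $\h^d$. The gradient of $f$ at a fixed point is again fixed, which is the principle of symmetric criticality \cite{palais}. Thus $f'(X)w=0$ for all $X\in\h^d$ and $w\in W$.

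Next, as $\langle\nabla_iw_j,\nabla_jw_i\rangle=\langle\nabla_j^*w_j,\nabla_i^*w_i\rangle$, we obtain for $w\in W$
\[
f''(0)(w,w)=\sum_{i<j}|\nabla_iw_j-\nabla_jw_i|^2=\langle\Delta w,w\rangle-\Big|\sum_i\nabla_i^*w_i\Big|^2=\langle\Delta w,w\rangle .
\]
This form is positive definite, and Taylor's formula in $w$ yields
\[
f(X+w)=f(X)+\big(1+O(|X|+|w|)\big)\tfrac12\langle\Delta w,w\rangle .
\]

In the matrix model, $f(X)=Y(X)$. On the lattice, $f(X)$ is the sum of the terms $\mathbf s(e^{X_i}e^{X_j}e^{-X_i}e^{-X_j})$. Write $e^{X_i}e^{X_j}e^{-X_i}=e^{X_j+R}$, where
\[
R=(e^{\ad X_i}-1)X_j=[X_i,X_j]+O\big(|X|\,|[X_i,X_j]|\big).
\]
The smooth map $(X_j,R)\mapsto\log(e^{X_j+R}e^{-X_j})$ vanishes for $R=0$, and its derivative in $R$ at the origin is the identity. So the logarithm of the group commutator is also $[X_i,X_j]+O(|X|\,|[X_i,X_j]|)$, and $f(X)=(1+O(|X|))Y(X)$.

(3) At the point $c(X)$, the role of $\nabla_i$ is played by $e^{\ad X_i}\tau_i-1$, respectively $\nabla_i+\ad X_i$. These operators preserve $\h$ and $\m$. For small $X$ they have no common kernel in $\m$, while their common kernel in $\h$ is the centralizer of $X$.
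\end{proof}

The error in (2) is multiplicative, so the formula remains useful arbitrarily close to the singular zeros of $Y$.

\begin{corollary}\label{cor:order}
Suppose that $\omega_{\lambda,b}^{-1}e^{-\beta Y}dX$ converges on $\h^d$ to a Radon measure $\nu_\h$ whose support contains $0$. Then $F$ has order $(\lambda+\frac12\dim W,\,b)$ at $A$, with
\begin{equation}\label{eq:nuA}
\nu_A=(2\pi)^{\dim W/2}\,\D_A^{1-d/2}\;\Theta_*(dy\otimes\nu_\h\otimes\delta_0).
\end{equation}
\end{corollary}

\begin{proof}
On a small enough neighbourhood of $0$, the factor in Proposition \ref{prop:normal}(2) lies between $1-\eta$ and $1+\eta$, and so does the Jacobian of $\Theta$ divided by $\D_A^{1/2}$. Furthermore,
\[
\beta^{\dim W/2}e^{-\beta\langle\Delta w,w\rangle/2}dw\longrightarrow(2\pi)^{\dim W/2}\,\D_A^{(1-d)/2}\,\delta_0 .
\]
Replacing $\beta$ by $(1\pm\eta)\beta$ in the exponentials changes the limits by a factor $1+O(\eta)$, and the assertion follows.
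\end{proof}

We call a zero $A$ \emph{regular} if $\h_A$ is abelian. By Proposition \ref{prop:normal}, the set $\Reg F$ of regular zeros is open in $F^{-1}(0)$. Near $A$ it is a submanifold with tangent space $\nabla\m\oplus\h^d$, and the normal Hessian of $F$ is $\Delta|_W$. So the classical method of Laplace gives, near a regular zero,
\begin{equation}\label{eq:reg}
\beta^{\dim W/2}e^{-\beta F}dM\longrightarrow(2\pi)^{\dim W/2}\,\D^{(1-d)/2}\,d(\Reg F),
\end{equation}
where $\D$ is the function $A\mapsto\D_A$.

\section{Asymptotics for the matrix integrals}\label{sec:matrix}

\subsection*{The dimension count}
A compact simple Lie algebra of rank $r$ and Coxeter number $h$ has dimension $r(h+1)$, and $h-1$ is the height of its highest root \cite[Ch.~VI, \S1.11]{bourbaki}. We call it \emph{subcritical}, \emph{critical} or \emph{supercritical} according as $(d-2)h-d$ is negative, zero or positive. Thus it is subcritical if $d=2$, or if $d=3$ and the algebra is $\su(2)$. The critical cases are $\su(3)$ for $d=3$, and $\su(2)$ for $d=4$.

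Let $\h$ be a compact Lie algebra whose simple ideals have ranks $r_l$ and Coxeter numbers $h_l$. We define
\[
\delta(\h)=\frac{d-1}2\rk\h+\frac14\sum_lr_l\big((d-2)h_l-d\big)_+,\qquad\lambda(\h)=\frac{d-1}2\dim\h-\delta(\h),
\]
and let $b(\h)$ be the number of critical ideals. These three quantities are additive in direct sums. If $\h$ is simple and not subcritical, then
\[
\delta(\h)=\frac{d-2}4\dim\h,\qquad\lambda(\h)=\frac d4\dim\h.
\]
By a \emph{Levi subalgebra} we mean the centralizer of an abelian subalgebra. It has full rank.

\begin{lemma}\label{lem:count}
Let $\kk$ be compact and simple, and let $\h$ be a proper subalgebra. If $\kk$ is supercritical, then $\delta(\h)<\delta(\kk)$. Otherwise all simple ideals of $\h$ are subcritical, so that $b(\h)=0$ and $\delta(\h)=\frac{d-1}2\rk\h\leq\delta(\kk)$.
\end{lemma}

\begin{proof}
The second assertion follows from the list above, since $\su(2)$ is the only compact simple algebra of dimension less than $8$.

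Let $\kk$ be supercritical, of rank $r$ and Coxeter number $h$. Write $\h=\h_1\oplus\h_2$ as a sum of ideals, $\h_1$ being the sum of the supercritical ones, and put $k=\rk\h_2$. Then
\[
\delta(\h)=\frac{d-2}4\dim\h_1+\frac{d-1}2\,k .
\]
If $k=0$ we are done, because $\dim\h_1<\dim\kk$ and $d>2$.

If $k>0$, let $\lv\subset\kk$ be the centralizer of a Cartan subalgebra of $\h_2$. Then $\h_1\subset[\lv,\lv]$, and $[\lv,\lv]$ has rank at most $r-k$. The simple roots of $\lv$ can be chosen among those of $\kk$. Comparing heights, we see that the simple ideals of $\lv$ have Coxeter numbers at most $h$. Hence $\dim\h_1\leq(r-k)(h+1)$, and
\[
\delta(\kk)-\delta(\h)\geq\frac{d-2}4\,k(h+1)-\frac{d-1}2\,k=\frac k4\big((d-2)h-d\big)>0.\qedhere
\]
\end{proof}

\subsection*{The iteration}
Let $\kk$ be simple, $K$ a compact, connected group with this Lie algebra, and $T$ a maximal torus with Lie algebra $\tor$ and Weyl group $\mathcal W$. Let $\Phi\subset\tor^*$ be the set of all roots, normalized so that $\ad\theta$ has the eigenvalues $\sqrt{-1}\,\alpha(\theta)$. For $\theta\in\tor^d$ we regard $\alpha(\theta)$ as a vector in $\R^d$. Let $\nu^{\mathrm{reg}}$ be the $K$-invariant measure on $\kk^d$ given on invariant functions by
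\begin{equation}\label{eq:nureg}
\nu^{\mathrm{reg}}(\varphi)=c_\kk\int_{\tor^d}\varphi(\theta)\prod_{\alpha\in\Phi}|\alpha(\theta)|^{2-d}\,d\theta,\qquad c_\kk=\frac{(2\pi)^{(d-1)|\Phi|/2}\vol(K/T)}{|\mathcal W|}.
\end{equation}
In the critical and in the supercritical case, respectively, we put
\begin{equation}\label{eq:J}
J_\kk=\frac{c_\kk}4\int_{\{\theta\in\tor^d:\,|\theta|=1\}}\prod_{\alpha\in\Phi}|\alpha(\theta)|^{2-d}\,d\theta,\qquad J_\kk=\int_{\kk^d}e^{-Y}dX .
\end{equation}

\begin{theorem}\label{thm:matrix}
Let $\kk$ be a compact Lie algebra with an invariant inner product. Then
\[
\omega_{\lambda(\kk),b(\kk)}^{-1}\,e^{-\beta Y}dX\longrightarrow\nu_\kk\qquad\text{on }\kk^d,
\]
where $\nu_\kk$ is a Radon measure whose support contains $0$. If all simple ideals of $\kk$ are subcritical, then $\nu_\kk$ is carried by $\Reg Y$. For simple $\kk$, one has $\nu_\kk=\nu^{\mathrm{reg}}$ in the subcritical case, and $\nu_\kk=J_\kk\delta_0$ with $0<J_\kk<\infty$ otherwise.
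\end{theorem}

\begin{proof}
We use induction on $\dim\kk$. If $\kk$ is abelian, then $Y=0$ and $\nu_\kk$ is Lebesgue measure. In general, $\kk$ is the orthogonal sum of its centre and its simple ideals, and $e^{-\beta Y}dX$ is the corresponding product measure. We may therefore assume that $\kk$ is simple.

The isotropy algebra $\h_A$ of a zero $A\neq0$ is a proper Levi subalgebra. By the induction hypothesis and Corollary \ref{cor:order}, the order of $Y$ at $A$ is
\begin{equation}\label{eq:order}
\Big(\frac{d-1}2\dim\kk-\delta(\h_A),\ b(\h_A)\Big).
\end{equation}
Only finitely many values occur. Let $(\lambda',b')$ be the leading one. By Lemma \ref{lem:glue},
\begin{equation}\label{eq:punctured}
\omega_{\lambda',b'}^{-1}\,e^{-\beta Y}dX\longrightarrow\nu'\neq0\qquad\text{on }\kk^d\setminus\{0\},
\end{equation}
and Lemma \ref{lem:cone} applies with $\gamma=4\lambda'-d\dim\kk$. If $\kk$ is supercritical, Lemma \ref{lem:count} gives
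\begin{equation}\label{eq:gamma}
\gamma=4\big(\delta(\kk)-\max_{A\neq0}\delta(\h_A)\big)>0,
\end{equation}
and the assertion is Lemma \ref{lem:cone}(3).

Now let $\kk$ be critical or subcritical, of rank $r$ and Coxeter number $h$. By Lemma \ref{lem:count}, all orders \eqref{eq:order} are equal to $((d-1)rh/2,\,0)$, so that $\gamma=r((d-2)h-d)$. By the same lemma and the induction hypothesis, each $\nu_{\h_A}$ is carried by regular zeros. Formula \eqref{eq:nuA} and Proposition \ref{prop:normal}(3) show that the same holds for $\nu_A$ near $A$, and hence for $\nu'$. Thus $\nu'$ is given by \eqref{eq:reg}.

The map $(gT,\theta)\mapsto\Ad(g)\theta$, restricted to those $\theta\in\tor^d$ with $\alpha(\theta)\neq0$ for all $\alpha$, is a $|\mathcal W|$-fold covering of $\Reg Y$. Its Jacobian is $\D_\theta^{1/2}$, and $\D_\theta=\prod_{\alpha\in\Phi}|\alpha(\theta)|^2$. Therefore $\nu'=\nu^{\mathrm{reg}}$. Parts (1) and (2) of Lemma \ref{lem:cone} complete the proof.
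\end{proof}

\section{Statement of the main result}\label{sec:main}

We return to the lattice, and begin with an arbitrary group and an arbitrary twist. Pairs $(\delta,b)$ are ordered lexicographically.

\begin{theorem}\label{thm:general}
Let $G$ be a compact, connected Lie group of dimension $m$, and let $\zeta$ be a twist for which \eqref{eq:comm} has a solution. Let $(\delta,b)$ be the maximum of $(\delta(\h),b(\h))$, where $\h$ runs through the centralizers in $\g$ of the solutions. Then there is a constant $C>0$ such that
\[
Z(\beta)\sim C\beta^{-\lambda}(\log\beta)^b,\qquad\lambda=\frac{d-1}2\,nm-\delta .
\]
The measures $\PP_\beta$ converge to a probability measure. Its support consists exactly of the flat connections $A$ for which the centralizer of $P(A)$ attains the maximum.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:matrix} and Corollary \ref{cor:order}, the order of $S$ at a flat connection $A$ is \eqref{eq:order} with $\dim\kk=nm$. Lemma \ref{lem:flat} identifies the algebras $\h_A$. Since $\A$ is compact, the assertions follow from Lemma \ref{lem:glue}.
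\end{proof}

For periodic boundary conditions, everything can be computed. Let $T$, $\Phi$ and $\mathcal W$ now refer to $G$, and put
\[
D(u)=\prod_{k\in V}\sum_{i=1}^d4\sin^2\frac{2\pi k_i+u_i}{2L_i},\quad u\in(\R/2\pi\Z)^d,\qquad D_0=\prod_{k\in V\setminus\{0\}}\sum_{i=1}^d4\sin^2\frac{\pi k_i}{L_i}.
\]
For $\theta\in\tor^d$, let
\[
\Psi(e^\theta)=\prod_{\alpha\in\Phi}D(\alpha(\theta))^{1-d/2}.
\]
If $Z_G$ is finite and $P(U)$ is close to $Z_G^d$, we write
\[
P_i(U)=\kappa_i\exp(L_i\xi_i),\qquad\kappa\in Z_G^d,\quad\xi\in\g^d\text{ small}.
\]
We extend $\kappa$ and $\xi$ to measurable functions on $\A$ in any way.

\begin{theorem}\label{thm:main}
Let $G$ be a compact, connected Lie group with simple Lie algebra, of dimension $m$, rank $r$ and Coxeter number $h$, and let $\zeta=1$. Then $Z(\beta)\sim C\beta^{-\lambda}(\log\beta)^b$, and the following holds under $\PP_\beta$ as $\beta\to+\infty$.
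\begin{enumerate}
\item If $2/d+1/h>1$, then $\lambda=\frac{d-1}2(nm-r)$, $b=0$, and
\[
C=\frac{(2\pi)^\lambda(\vol G)^n}{|\mathcal W|\vol T}\;n^{(d-3)r/2}D_0^{(2-d)r/2}\int_{T^d}\Psi(t)\,dt<\infty .
\]
The holonomies $P$ converge in law to $gtg^{-1}$, where $g\in G$ is Haar distributed, and $t\in T^d$ is independent of $g$ and has density proportional to $\Psi$.
\item If $2/d+1/h\leq1$, then $\lambda=\frac{d-1}2(n-1)m+\frac d4m$, and
\[
C=|Z_G|^d\,(2\pi)^{(d-1)(n-1)m/2}(\vol G)^{n-1}\big(n/D_0^2\big)^{(d-2)m/4}J_\g ,
\]
with $J_\g$ as in \eqref{eq:J}. The holonomies converge in law to a uniformly distributed element of $Z_G^d$. Furthermore:
\begin{enumerate}
\item if $2/d+1/h=1$, then $b=1$, and $-\log|\xi|/\log\beta$ converges in law to the uniform distribution on $[0,1/4]$;
\item if $2/d+1/h<1$, then $b=0$, and $(n\beta)^{1/4}\xi$ converges in law to $J_\g^{-1}e^{-Y}dX$ and is asymptotically independent of $\kappa$.
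\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{proof}
The trivial tuple has centralizer $\g$. By Lemma \ref{lem:count}, the maximum in Theorem \ref{thm:general} is therefore $(\delta(\g),b(\g))$, which gives the values of $\lambda$ and $b$. In case (1) it is attained by the centralizers of rank $r$, and in case (2) only by $\g$ itself. Let $\nu$ be the limit of $\omega_{\lambda,b}^{-1}e^{-\beta S}dU$, so that $C=\nu(\A)$.

\smallskip
\emph{Case (1).} By Theorem \ref{thm:matrix}, \eqref{eq:nuA} and Proposition \ref{prop:normal}(3), $\nu$ is carried by the flat connections whose isotropy algebra is abelian of dimension $r$, and there it is given by \eqref{eq:reg}. The holonomies of such a connection centralize a maximal torus, and hence lie in it. Let $T^d_*$ be the set of $t\in T^d$ with centralizer $\tor$, and embed $T$ into $\G$ as the constant functions. By Lemma \ref{lem:flat},
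\[
\G/T\times T^d_*\ni(gT,t)\longmapsto g\cdot A^t
\]
covers the set in question $|\mathcal W|$ times.

At $A^t$, the algebra $\h$ consists of the constant $\tor$-valued functions. A variation $\dot\theta\in\tor^d$ of $t$ gives the tangent vector $a$ with $a_i(x)=\dot\theta_i$ for $x_i=L_i-1$, and $a_i(x)=0$ otherwise. This vector lies in $\nabla\m\oplus\h^d$, and its component in $\h^d$ is $(\dot\theta_i/L_i)_i$. The Jacobian of the covering is thus $\D_{A^t}^{1/2}\,n^{dr/2-r}$. We also have
\[
\vol(\G/T)=\frac{(\vol G)^n}{n^{r/2}\vol T},
\]
where on the right $T$ carries the metric of $G$.

Let $t=e^\theta$. On the functions with values in the root space of $\alpha$, the operators $\tau_i$ have the simple joint eigenvalues $\exp(\sqrt{-1}(2\pi k_i+\alpha(\theta_i))/L_i)$, $k\in V$. On $\tor$-valued functions they are the ordinary shifts. Hence
\[
\D_{A^t}=D_0^r\prod_{\alpha\in\Phi}D(\alpha(\theta)).
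\]
Inserting these expressions into \eqref{eq:reg} proves (1).

\smallskip
\emph{Case (2).} The support of $\nu$ is the union of the $|Z_G|^d$ disjoint orbits $\G\cdot A^\kappa$, $\kappa\in Z_G^d$. At a point $A$ of such an orbit, $\D_A=D_0^m$ and $\dim W=(d-1)(n-1)m$. The algebra $\h_A$ is $\g$ with its inner product multiplied by $n$. This multiplies $Y$ by $n$, and Lebesgue measure by $n^{dm/2}$, so that $\nu_{\h_A}=n^{dm/4}J_\g\delta_0$.

By gauge invariance, $\nu$ is a constant multiple of Riemannian volume on each orbit. Lemma \ref{lem:glue} and \eqref{eq:nuA} show that the constant is
\[
(2\pi)^{\dim W/2}\,\D_A^{(1-d)/2}\,n^{dm/4}J_\g .
\]
The orbit has volume $\D_A^{1/2}(\vol G)^{n-1}n^{-m/2}$. This gives $C$, and shows that all orbits have the same mass.

To find the law of $\xi$, we use a partition of unity near $\supp\nu$. It suffices to treat the measure $\varphi\,e^{-\beta S}dU$, where $\varphi\geq0$ is continuous and supported in a small chart $\Theta$ around a point $A\in\supp\nu$. For $X\in\h_A^d$ we have $P_i(c(X))=e^{L_iX_i(0)}P_i(A)$. Therefore $\kappa=P(A)$ in the chart, and
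\begin{equation}\label{eq:xi}
\xi(\Theta(y,X,w))=\Ad(e^{y(0)})X(0)+O(|w|).
\end{equation}

In case (b), substitute $X(0)=(n\beta)^{-1/4}X'$ and $w=\beta^{-1/2}w'$. By Proposition \ref{prop:normal}(2), $\beta S$ converges pointwise to $Y(X')+\frac12\langle\Delta w',w'\rangle$, where $Y$ is the potential of $\g$, and it is at least half of this quantity in the chart. Since $e^{-Y/2}$ is integrable, dominated convergence applies. Using \eqref{eq:xi} and the invariance of $e^{-Y}dX'$, we get for every bounded continuous $\psi$ on $\g^d$
\[
\beta^\lambda\int_\A\psi\big((n\beta)^{1/4}\xi\big)\,\varphi\,e^{-\beta S}dU\longrightarrow\nu(\varphi)\,J_\g^{-1}\int_{\g^d}\psi\,e^{-Y}dX' .
\]
This proves (b).

In case (a), fix $0<u<1/4$ and a small $\eta>0$. Choose the charts so small that the factor in Proposition \ref{prop:normal}(2) lies between $1-\eta$ and $1+\eta$. The region $|w|>\beta^{-1/3}$ contributes less than any power of $\beta$. Outside it, \eqref{eq:xi} shows that for large $\beta$
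\[
\{|X|\geq\beta^{-u+\eta}\}\subset\{|\xi|\geq\beta^{-u}\}\subset\{|X|\geq\beta^{-u-\eta}\}.
\]
For fixed $\rho>0$, the region $|X|>\rho$ contributes only $O(\beta^{-\lambda})$. So $\varphi\circ\Theta$ and the Jacobian may be replaced by their values at $(y,0,0)$. Applying \eqref{eq:log} to $(1\pm\eta)Y$, we find that the upper and lower limits of
\[
\omega_{\lambda,1}(\beta)^{-1}\int_{|\xi|\geq\beta^{-u}}\varphi\,e^{-\beta S}dU
\]
are $(4u+O(\eta))\nu(\varphi)$, with an implied constant independent of $\varphi$ and of the chart. We sum over the partition of unity and let $\eta\to0$. Thus $\PP_\beta(|\xi|\geq\beta^{-u})\to4u$, which is (a).
\end{proof}

\begin{corollary}\label{cor:volume}
In the situation of Theorem \ref{thm:general},
\[
\vol\{S\leq\epsilon\}\sim\frac C{\Gamma(\lambda+1)}\,\epsilon^\lambda\Big(\log\frac1\epsilon\Big)^b\quad(\epsilon\to0),\qquad\beta\int S\,d\PP_\beta\longrightarrow\lambda\quad(\beta\to+\infty).
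\]
\end{corollary}

\begin{proof}
The first statement follows from Karamata's Tauberian theorem \cite[XIII.5]{feller}. For the second, note that $\int e^{-t\beta S}d\PP_\beta=Z((1+t)\beta)/Z(\beta)$ tends to $(1+t)^{-\lambda}$ for all $t>-1$. These functions of $t$ are convex, so their derivatives at $t=0$ converge as well.
\end{proof}

\begin{example}
Take $n=1$, $G=\SU(N)$ and Wilson's action, so that $2S=\sum_{i<j}\|U_iU_j-U_jU_i\|^2$ in the Hilbert--Schmidt norm. If $(d-2)N>d$, the probability that $d$ independent Haar distributed matrices satisfy $2S\leq\epsilon^2$ is asymptotic to a constant times $\epsilon^{d(N^2-1)/2}$. This exponent is strictly smaller than the codimension $(d-1)(N^2-N)$ of the variety of commuting tuples. For $d=4$ and arbitrary $n$ and $N$, the mean action is asymptotic to $(N^2-1)(3n-1)/(2\beta)$.
\end{example}

\begin{example}
Let $G=\SU(N)$ with a twist. The irreducible unitary solutions of \eqref{eq:comm} all have the same dimension $k$, see \cite{bg}. A solution in $\SU(N)$ is a direct sum of $N_0=N/k$ of them, so by Schur's lemma its centralizer is isomorphic to a Levi subalgebra of $\su(N_0)$. The algebra $\su(N_0)$ itself occurs, for $N_0$ copies of one irreducible solution multiplied by suitable scalars. By Lemma \ref{lem:count}, Theorem \ref{thm:general} holds with $\delta=\delta(\su(N_0))$ and $b=b(\su(N_0))$. In particular, a logarithm appears exactly when $(d,N_0)$ is $(4,2)$ or $(3,3)$.
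\end{example}

\section{On the eigenvalues of Yang--Mills matrices}\label{sec:eigen}

We conclude with the tails of the limit law $\PP=J_\g^{-1}e^{-Y}dX$ in Theorem \ref{thm:main}. For $\g=\su(N)$, Krauth and Staudacher \cite{ks2} predicted, from a one-loop computation supported by simulations, that the eigenvalue density of a single matrix decays like $t^{-2N(d-2)+3d-5}$.

Let $\g$ be simple and supercritical. Let $(\delta',b')$ be the maximum of $(\delta(\lv),b(\lv))$ over the proper Levi subalgebras $\lv$ of $\g$. Each of these is the centralizer of a non-zero commuting tuple. So the exponent in \eqref{eq:gamma} is $\gamma=4(\delta(\g)-\delta')$, and the support of the measure $\nu'$ in \eqref{eq:punctured} is the set of non-zero commuting tuples whose centralizer attains the maximum.

\begin{proposition}\label{prop:tail}
Let $p:\g^d\to\R$ be continuous and positively homogeneous of degree $1$. Under $\PP$, the law of $p$ has a density $\rho_p$ on $(0,\infty)$, and
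\[
\lim_{t\to+\infty}t^{\gamma+1}(\log t)^{-b'}\rho_p(t)=4^{b'}\gamma\,J_\g^{-1}\,\nu'\{p>1\}.
\]
\end{proposition}

\begin{proof}
Put $\ell=dm$ and $a=4^{b'}J_\g^{-1}\nu'\{p>1\}$. By scaling and \eqref{eq:tail},
\[
\PP(p>t)=J_\g^{-1}t^\ell\int_{p>1}e^{-t^4Y}dX=(a+o(1))\,t^{-\gamma}(\log t)^{b'}.
\]
On the cone $\{p>0\}$, write $X=tX'$ with $p(X')=1$. Lebesgue measure then takes the form $t^{\ell-1}dt\otimes d\mu(X')$. Hence $\rho_p(t)=t^{\ell-1}f(t)$, where $f(t)=J_\g^{-1}\int e^{-t^4Y}d\mu$ is non-increasing. For $v>1$ it follows that
\[
f(vt)\,t^\ell\,\frac{v^\ell-1}\ell\leq\PP(t<p\leq vt)\leq f(t)\,t^\ell\,\frac{v^\ell-1}\ell .
\]
The middle term is $(a(1-v^{-\gamma})+o(1))\,t^{-\gamma}(\log t)^{b'}$. Letting first $t\to+\infty$ and then $v\to1$, we obtain $t^{\ell+\gamma}(\log t)^{-b'}f(t)\to a\gamma$.
\end{proof}

\begin{theorem}\label{thm:eigen}
Let $\g=\su(N)$ with $(d-2)N>d$, and let $\rho$ be the mean density of the eigenvalues of the Hermitian matrix $-\sqrt{-1}\,X_1$ under $\PP$. There is a constant $C_{N,d}>0$ such that, as $t\to+\infty$,
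\[
\rho(t)\sim C_{N,d}\;t^{-2N(d-2)+3d-5}\cdot
\begin{cases}
\log t,&(N,d)=(3,4)\text{ or }(4,3),\\
1,&\text{otherwise.}
\end{cases}
\]
\end{theorem}

\begin{proof}
The proper Levi subalgebras correspond to the partitions $N=\sum_lN_l$ with at least two parts, and
\[
\delta(\lv)=\frac{d-1}2(N-1)+\frac14\sum_lE(N_l),\qquad E(k)=(k-1)\big((d-2)k-d\big)_+ .
\]
Since $\sum_l(N_l-1)\leq N-2$ and $N_l\leq N-1$, we have $\sum_lE(N_l)\leq E(N-1)$. Equality holds for the partition $(N-1,1)$, and only for this one if $E(N-1)>0$.

The hypothesis leaves three possibilities. If $N=2$, the only proper Levi subalgebra is a torus, and $b'=0$. If $\su(N-1)$ is supercritical, then $E(N-1)>0$, and again $b'=0$. If $\su(N-1)$ is critical, then $(N,d)$ is $(3,4)$ or $(4,3)$, and $b'=1$. In each case the partition $(N-1,1)$ attains $(\delta',b')$, and
\[
\gamma=E(N)-E(N-1)=2(d-2)(N-1)-d .
\]

Now $\rho=\frac1N\sum_l\rho_{p_l}$ on $(0,\infty)$, where $p_1\geq\dots\geq p_N$ are the eigenvalues of $-\sqrt{-1}\,X_1$, and Proposition \ref{prop:tail} applies to each term. The tuple with $X_1=2\sqrt{-1}\operatorname{diag}(N-1,-1,\dots,-1)$ and $X_2=\dots=X_d=0$ lies in the support of $\nu'$ and satisfies $p_1>1$. Hence $\nu'\{p_1>1\}>0$, and the theorem follows.
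\end{proof}

\end{document}
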